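\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}^+(2,\R)}

\title{Illumination on flat spheres and in irrational polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Flat metric, Conical singularities, Saddle connection, Illumination problem, Irrational billiard, Immersed ellipse}

\begin{document}
\begin{abstract}
Two points of a flat surface form a dark pair if every geodesic between them passes through a conical singularity. We show that an open and dense set of flat spheres has no dark pair. We also show that on every flat surface, whatever its holonomy, the dark pairs have Hausdorff dimension at most two, which is optimal. It follows that the illumination problem has a positive answer for an open and dense set of $n$-gons, and that in any polygon almost every light source illuminates everything except a set of dimension zero.
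\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a \textit{flat surface} we mean a closed, connected, oriented surface $X$ assembled from finitely many Euclidean triangles. Its metric is flat away from a finite nonempty set $\Sigma$ of \textit{singularities}, among which we allow marked points of angle $2\pi$. In genus zero we speak of a \textit{flat sphere}. For $n\ge3$, the flat spheres with $n$ labelled singularities form a manifold $\mathcal F_n$, with the edge lengths of a triangulation as local coordinates. In particular, the cone angles vary in $\mathcal F_n$.

\begin{defn}
A \textit{trajectory} is a geodesic segment of positive length whose interior avoids $\Sigma$. A point $x$ \textit{illuminates} a point $y$ if some trajectory joins them. Otherwise $(x,y)$ is a \textit{dark pair}. We write $Z(X)\subset X\times X$ for the set of dark pairs and $D_x$ for the set of points that $x$ does not illuminate.
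\end{defn}

Fu and Tahar \cite{FT} bound from above the number of saddle connections with few self-intersections on flat spheres whose angles need not be rational. We address the opposite question: is there at least one trajectory with prescribed endpoints? Shortest paths do not settle it, because they may pass through singularities of angle at least $2\pi$. For finite holonomy the question is well understood through the action of $\GL$ on translation surfaces. A surface with infinite holonomy has no compact translation cover, and that theory does not apply to it. We use three tools:
\begin{enumerate}
\item a stronger form of illumination that survives deformations of the metric, see Section~\ref{sec:lit};
\item a dense family of rational flat spheres whose translation covers have dense orbits, see Section~\ref{sec:rational};
\item averages over long and thin immersed ellipses, see Section~\ref{sec:ellipses}.
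\end{enumerate}

\begin{thm}\label{thm:generic}
For every $n\ge3$, there is an open and dense subset of $\mathcal F_n$ whose elements have no dark pair. On such a flat sphere any two points, singular or not and distinct or not, are joined by a trajectory.
\end{thm}

Theorem~\ref{thm:generic} is proved in Section~\ref{sub:generic}.

\begin{rmk}
The metrics of convex polyhedra with $n$ vertices form an open subset of $\mathcal F_n$. So a generic convex polyhedron has a saddle connection from each vertex to itself. Four of the five Platonic solids have no such saddle connection; see \cite{AAH}.
\end{rmk}

The second result has no genericity assumption, and holds in any genus.

\begin{thm}\label{thm:all}
Let $X$ be a flat surface.
\begin{enumerate}
\item The set $Z(X)$ has Hausdorff dimension at most $2$.
\item If $B,B'\subset X$ are compact sets of positive logarithmic capacity, then some point of $B$ illuminates some point of $B'$.
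\end{enumerate}
\end{thm}

The proof is given in Section~\ref{sec:bounds}. Every compact set of positive Hausdorff dimension has positive logarithmic capacity.

The bound in (1) is attained. Take a double cover of a flat torus $\C/\Lambda$ branched over the four points of $\frac12\Lambda/\Lambda$. If $x$ and $y$ lie over opposite points, the midpoint of a trajectory from $x$ to $y$ would be a branch point. This gives a two-dimensional family of dark pairs.

\begin{cor}\label{cor:slices}
On any flat surface, $D_x$ has Hausdorff dimension zero for almost every $x$. The set of points $x$ for which $D_x$ has positive area has Hausdorff dimension zero.
\end{cor}

The main application is to billiards. The \textit{illumination problem}, attributed to Straus and published by Klee \cite{Klee}, asks whether a polygonal room with mirrored walls is entirely lit by a candle placed at any point, or at least at some point. A ray that hits a vertex is absorbed. Tokarsky \cite{Tok} found rooms containing a dark pair. O'Rourke and Petrovici \cite{OP} conjectured that the dark points always have zero area.

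For polygons whose angles are rational multiples of $\pi$, much is known. After work of Hubert, Schmoll and Troubetzkoy \cite{HST}, Leli\`evre, Monteil and Weiss \cite{LMW} proved that each point leaves only finitely many points dark. Wolecki \cite{Wol} showed that there are only finitely many dark pairs, and Apisa and Wright \cite{AW} analysed the blocked pairs on translation surfaces. We know of no earlier result of this kind for a general irrational polygon.

\begin{thm}\label{thm:billiard}
\leavevmode
\begin{enumerate}
\item For every $n\ge3$, an open and dense set of simple $n$-gons consists of polygons that are entirely illuminated from each of their points.
\item In every polygon, rational or not, almost every point illuminates everything except a set of Hausdorff dimension zero. Every point outside a set of Hausdorff dimension zero illuminates almost everything.
\end{enumerate}
\end{thm}

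So the rooms with a dark pair are nowhere dense, and the conjecture of O'Rourke and Petrovici holds in every polygon for all sources outside a set of dimension zero. These results fall short of a complete solution. We do not show that the open set in (1) has full measure. Nor do we show that every irrational polygon is illuminated from some point, or say anything about one prescribed source in one prescribed irrational polygon.

Several ideas are borrowed. Passing from rational to generic polygons goes back to Zemlyakov and Katok \cite{ZK}. The fact that darkness is a closed and affine invariant condition is the starting point of \cite{LMW}. Section~\ref{sec:rational} adapts an argument of Mirzakhani and Wright \cite{MW}. Orbit closures of such covers have recently been studied in greater generality, see \cite{AA} and the references in \cite{HB}; we prove the case we need directly and claim no novelty for it. The energy inequality of Section~\ref{sub:energy} is the flat case of a computation of Guillemin and Kazhdan \cite{GK}, and the same operators appear in Forni's work \cite{For} on translation surfaces. For triangles with an irrational angle, Proposition~\ref{prop:invariant} follows from the ergodicity theorem of \cite{OAI}, which we do not use.

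\section{Stable illumination}\label{sec:lit}

\subsection{Lit pairs}

A trajectory issued from a singularity does not serve the points hidden just behind that singularity. To obtain an open condition we have to record directions.

Let $\widehat X$ be the compact surface with boundary obtained from $X$ by replacing each singularity with its circle of directions. The length of this circle is the cone angle.

\begin{defn}
A pair $(u,v)\in\widehat X\times\widehat X$ is \textit{lit} if the underlying points are joined by a trajectory $\gamma$ with the following property. At each singular endpoint, the direction in which $\gamma$ leaves that endpoint is at angular distance strictly less than $\pi$ from the prescribed direction $u$ or $v$. The surface is \textit{fully lit} if all pairs are lit.
\end{defn}

A fully lit surface has no dark pair. In the next lemma, $(X_s)$ is a family of flat surfaces with a common triangulation whose edge lengths are continuous in $s$. We identify the spaces $\widehat X_s$ by piecewise affine maps.

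\begin{lem}\label{lem:open}
The set of triples $(s,u,v)$ such that $(u,v)$ is lit in $X_s$ is open. The set of $s$ such that $X_s$ is fully lit is open.
\end{lem}

\begin{proof}
Let $\gamma$ show that $(u,v)$ is lit, and develop it onto $[0,\ell]\subset\C$. Choose $\epsilon>0$ so that the prescribed directions make angles less than $\pi-2\epsilon$ with $\gamma$. Let $\Omega$ be a thin neighbourhood of $[0,\ell]$. At each singular endpoint, remove from $\Omega$ the open sector of half-angle $\epsilon$ opposite to $\gamma$. The inverse of the developing map extends to $\Omega$ as a local isometry meeting $\Sigma$ at most at $0$ and $\ell$. For $s'$ near $s$ the same holds in $X_{s'}$, with $\ell$ slightly changed.

Points $u',v'$ close to $u,v$ lift to points or directions near $0$ and $\ell$ that lie outside the sectors of half-angle $2\epsilon$. The segment joining the two lifts makes an angle less than $\epsilon$ with the real axis. It therefore stays in $\Omega$, and its interior contains no singular endpoint of $\gamma$. If $u'$ or $v'$ is a direction, its angle with the segment is less than $\pi-\epsilon$. So $(u',v')$ is lit in $X_{s'}$.

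The second assertion follows from the first by compactness of $\widehat X\times\widehat X$.
\end{proof}

\subsection{Surfaces with one cylinder}

A translation surface is a \textit{one-cylinder surface} if it is obtained from a cylinder $C=(\R/\ell\Z)\times[0,h]$ by gluing the top to the bottom by piecewise translations, with all singularities on the boundary of $C$.

\begin{lem}\label{lem:cylinder}
A one-cylinder surface is fully lit.
\end{lem}

\begin{proof}
The horizontal directions cut the circle of directions at a singularity into closed arcs of length $\pi$. Each arc is attached to a point of $\partial C$, alternately on the bottom and on the top. Say that $c\in C$ \textit{represents} $u$ if $u$ is a regular point and is the image of $c$, or if $u$ belongs to the arc attached to $c$.

Suppose that $u$ and $v$ have representatives that do not lie on the same boundary circle. Then a segment of positive length, with interior in the interior of $C$, joins these representatives. At a singular endpoint its direction is interior to the attached arc, so it is at distance less than $\pi$ from every direction of that arc. Hence $(u,v)$ is lit.

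Regular boundary points and horizontal directions have representatives on both circles. It remains to treat two non-horizontal directions $u,v$ represented on the same circle, say the bottom. Let $\theta\in(0,\pi)$ be the angle between $u$ and the rightward horizontal direction that bounds its arc. This horizontal direction also bounds an arc attached to a point $c$ of the top. Join $c$ to the representative of $v$ by a segment that winds many times to the right. Its angle $\varphi$ with the horizontal is as small as we like, and it leaves $c$ at distance at most $\theta+\varphi<\pi$ from $u$. At the other end the condition holds as before.
\end{proof}

\begin{prop}\label{prop:orbit}
A translation surface whose $\GL$-orbit is dense in a connected component of its stratum is fully lit.
\end{prop}

\begin{proof}
Every component contains a one-cylinder surface \cite{KZ,Zor}. By Lemmas~\ref{lem:open} and~\ref{lem:cylinder}, the orbit contains a fully lit surface. A linear map sends trajectories to trajectories and half-planes to half-planes, so it preserves the property that an angle is less than $\pi$. Thus every surface in the orbit is fully lit.
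\end{proof}

\section{Rational flat spheres}\label{sec:rational}

\subsection{Cyclic covers}

Let $\mathcal A$ be the set of $\alpha\in(0,\infty)^n$ with $\sum\alpha_i=n-2$. For $\alpha\in\mathcal A$ and distinct complex numbers $z=(z_1,\dots,z_n)$, consider the multivalued form
\[
\omega_z=\prod_{i=1}^n(\xi-z_i)^{\alpha_i-1}\,d\xi .
\]
The metric $|\omega_z|$ defines a flat sphere $X(z,\alpha)$ with angle $2\pi\alpha_i$ at $z_i$. It depends continuously on $(z,\alpha)$, and up to scale every element of $\mathcal F_n$ is of this form \cite{Tr}.

Suppose that $\alpha_i=a_i/p$, where $p$ is an odd prime and the integers $a_i\ge2$ are not divisible by $p$. Then $\omega_z$ is a holomorphic form on a cyclic cover $Y=Y(z,\alpha)$ of degree $p$. There is a single point above $z_i$. It is a zero of order $a_i-1$, and $\omega_z$ has no other zero.

Put $\zeta=e^{2\pi i/p}$ and let $T$ be the deck transformation with $T^*\omega_z=\zeta\omega_z$. Write $H_a$ for the $\zeta^a$-eigenspace of $T^*$ in $H^1(Y;\C)$. Since $Y/T$ is a sphere,
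\[
H^1(Y;\C)=\bigoplus_{a\in(\Z/p)^\times}H_a .
\]
As $T$ fixes every zero, $H_1$ is also the $\zeta$-eigenspace in cohomology relative to the zeros.

We use the following results. The group $\mathrm{Aut}(\C)$ acts on $H^1(Y;\C)$ through the coefficients.
\begin{itemize}
\item[(R1)] Every $\GL$-orbit closure $\mathcal M$ is, in period coordinates, locally a finite union of linear subspaces defined over $\R$. There are countably many orbit closures \cite{EMM}.
\item[(R2)] Let $E\subset H^1(Y;\C)$ be the image of the tangent space of $\mathcal M$. Two conjugates $\sigma E$ and $\tau E$, with $\sigma,\tau\in\mathrm{Aut}(\C)$, either coincide, or have zero intersection and are orthogonal for the intersection form \cite{Wr}. Along $\mathcal M$, each conjugate is locally constant and is the sum of its intersections with $H^{1,0}$ and $H^{0,1}$ \cite{Fil}.
\item[(R3)] If $E=H^1(Y;\C)$, then $\mathcal M$ is a connected component of a stratum or consists of hyperelliptic surfaces \cite[Theorem~1.1]{MW}.
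\end{itemize}

Call $z$ \textit{general} for $\alpha$ if the space $E$ of the orbit closure of $Y(z,\alpha)$ contains $H_1$.

\begin{lem}\label{lem:general}
General configurations are dense in $\C^n$, and general real configurations are dense in $\R^n$.
\end{lem}

\begin{proof}
Let $U$ be a small ball of configurations. We first check that the classes $[\omega_z]$, $z\in U$, span $H_1$. Lift a geodesic triangulation of $X(z,\alpha)$ to $Y$, and change the periods of its edges by a small class $\beta\in H_1$. We obtain a translation surface on which $T$ still acts by a rotation of angle $2\pi/p$. Its quotient is a nearby flat sphere with the same angles. Hence $[\omega_z]+\beta$ is a multiple of $[\omega_{z'}]$ for some $z'\in U$.

The map $z\mapsto[\omega_z]$ is holomorphic. So if a linear subspace does not contain $H_1$, its preimage is a proper analytic subset of $U$. Such a subset is closed and nowhere dense in $U$, and so is its trace on $U\cap\R^n$. By (R1) only countably many subspaces have to be avoided, and Baire's theorem applies.
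\end{proof}

\subsection{Dense orbits}

Fix a general $z$, write $\omega=\omega_z$, and put
\[
\Gamma=\{a\in(\Z/p)^\times : H_a\subset E\}.
\]
If $\sigma(\zeta)=\zeta^a$, then $\sigma H_b=H_{ab}$. When $a\in\Gamma$, the spaces $\sigma E$ and $E$ both contain $H_a$, so they coincide by (R2). It follows that $\Gamma$ is a subgroup. It contains $-1$ because $E$ is defined over $\R$.

\begin{lem}\label{lem:link}
Let $j\not\equiv\pm1 \pmod p$ be an integer. Suppose there are integers $m_i$ such that the numbers $\epsilon_i=j\alpha_i-m_i$ satisfy $\sum\epsilon_i=0$ and $|\epsilon_i|<\alpha_i$. Then $(1+j)/(1-j)\in\Gamma$.
\end{lem}

\begin{proof}
The function
\[
g=\prod_i(\xi-z_i)^{\epsilon_i}=(\omega/d\xi)^j\prod_i(\xi-z_i)^{j-m_i}
\]
is meromorphic on $Y$, and $T^*g=\zeta^jg$. It is finite and nonzero above $\infty$. Since $\alpha_i\pm\epsilon_i>0$, the forms $g\omega\in H_{1+j}$ and $g^{-1}\omega\in H_{1-j}$ are holomorphic.

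Choose $\sigma,\tau$ with $\sigma(\zeta)=\zeta^{1+j}$ and $\tau(\zeta)=\zeta^{1-j}$. Then $g\omega\in\sigma E$ and $g^{-1}\omega\in\tau E$. Suppose that $\sigma E\ne\tau E$.

For small real $t$, the form $\omega+t\bar\omega$ defines a surface $Y_t$ in the orbit of $Y$. By (R2), the spaces $\sigma E\cap H^{1,0}(Y_t)$ form a smooth bundle. Let $\eta_t$ be a section with $\eta_0=g\omega$. Orthogonality gives $\int_Y\eta_t\wedge g^{-1}\omega=0$ for all $t$. But the Ahlfors--Rauch formula gives
\[
\frac{d}{dt}\Big|_{t=0}\int_Y\eta_t\wedge g^{-1}\omega
=\int_Y g\,\bar\omega\wedge g^{-1}\omega=\int_Y\bar\omega\wedge\omega\ne0 .
\]
So $\sigma E=\tau E$, and $E=\tau^{-1}\sigma E$ contains $H_{(1+j)/(1-j)}$.
\end{proof}

\begin{prop}\label{prop:dense}
There is a dense set of $\alpha\in\mathcal A$, each with prime denominator, such that for every general $z$ the orbit of $Y(z,\alpha)$ is dense in a connected component of its stratum.
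\end{prop}

\begin{proof}
It is enough to approximate a point $\alpha^0\in\mathcal A$ whose coordinates $\alpha_i^0=b_i/N$ are rational, pairwise distinct and not integers. Put
\[
c=\frac{\min_i\alpha_i^0}{2Nn},\qquad K=\lceil 2/c\rceil .
\]
By Dirichlet's theorem there are arbitrarily large primes $p\equiv-1\pmod{2K!}$. For these, $(p-1)/2\equiv-1\pmod{K!}$, so $(p-1)/2$ has no divisor between $2$ and $K$.

Choose integers $a_i$ with $|a_i-p\alpha_i^0|\le n$ and $\sum a_i=p(n-2)$, and let $\alpha_i=a_i/p$. For large $p$, the point $\alpha$ is close to $\alpha^0$, and the $a_i$ are distinct, at least $2$ and prime to $p$.

For $1\le l\le cp$, take $j=Nl$ and $m_i=lb_i$. Then $2\le j<p/2$, the numbers $\epsilon_i=Nl(\alpha_i-\alpha_i^0)$ have sum zero, and
\[
|\epsilon_i|\le Nln/p\le\alpha_i^0/2<\alpha_i .
\]
The map $j\mapsto(1+j)/(1-j)$ is injective modulo $p$, so Lemma~\ref{lem:link} gives $|\Gamma|\ge\lfloor cp\rfloor$. The index of $\Gamma$ is therefore at most $K$. It divides $(p-1)/2$ because $-1\in\Gamma$. Hence $\Gamma=(\Z/p)^\times$ and $E=H^1(Y;\C)$.

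By (R3), it remains to see that $Y$ is not hyperelliptic. A hyperelliptic involution $J$ sends $\omega$ to $-\omega$. The zeros have distinct orders, so $J$ fixes each of them. Since $J$ commutes with $T$, the map $T$ induces an automorphism of order $p$ of the sphere $Y/J$ with $n\ge3$ fixed points. This is impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generic}}\label{sub:generic}

\begin{proof}
Fully lit flat spheres form an open subset of $\mathcal F_n$ by Lemma~\ref{lem:open}. Let $\alpha$ be as in Proposition~\ref{prop:dense} and let $z$ be general. Then $Y(z,\alpha)$ is fully lit by Proposition~\ref{prop:orbit}.

The zeros of $\omega_z$ are exactly the preimages of the singularities of $X(z,\alpha)$, so trajectories project to trajectories. The projection is surjective on circles of directions and does not increase angular distances. Thus $X(z,\alpha)$ is fully lit. By Lemma~\ref{lem:general}, these spheres and their rescalings are dense in $\mathcal F_n$.
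\end{proof}

\section{Geometry of immersed ellipses}\label{sec:ellipses}

In this section and the next, $X$ is an arbitrary flat surface of area one, and $\Theta$ is the sum of its cone angles. Let $M$ be the unit tangent bundle of $X\setminus\Sigma$, with projection $\mathrm{pr}$ and Liouville probability measure $m$. The average of a function $f$ over the fibres of $\mathrm{pr}$ is denoted by $f_0$. Unlabelled norms are $L^2$ norms.

\subsection{An energy inequality}\label{sub:energy}

In a flat chart $z=x+iy$, with $\theta$ the angle of the tangent vector, put
\[
V=\cos\theta\,\partial_x+\sin\theta\,\partial_y,\qquad
W=-\sin\theta\,\partial_x+\cos\theta\,\partial_y .
\]
These vector fields are globally defined on $M$ and commute. Their flows $V_t$ and $W_t$ are defined almost everywhere and preserve $m$. The first one is the geodesic flow.

\begin{lem}\label{lem:energy}
If $f\in L^2(M)$ is real and compactly supported, and $Vf,Wf\in L^2(M)$, then
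\[
\|\nabla f_0\|^2\le4\,\|Vf\|\,\|Wf\| .
\]
\end{lem}

\begin{proof}
Put $\eta_+=e^{i\theta}\partial_z$ and $\eta_-=e^{-i\theta}\partial_{\bar z}$, so that $V=\eta_++\eta_-$ and $W=i(\eta_+-\eta_-)$. Expand $f=\sum_kf_k$ in Fourier modes along the fibres. The operators $\eta_\pm$ commute, and the formal adjoint of $\eta_+$ is $-\eta_-$. Since $f_k$ has compact support,
\[
e_k:=\|\eta_+f_k\|^2=\|\eta_-f_k\|^2 ,
\]
and $\sum e_k<\infty$. We have
\[
(Vf)_k=\eta_+f_{k-1}+\eta_-f_{k+1},\qquad -i(Wf)_k=\eta_+f_{k-1}-\eta_-f_{k+1}.
\]
Hence $\mathrm{Re}\,\langle(Vf)_k,-i(Wf)_k\rangle=e_{k-1}-e_{k+1}$. Summing over $k\ge1$ gives $e_0+e_1\le\|Vf\|\,\|Wf\|$. Finally $4e_0=\|\nabla f_0\|^2$.
\end{proof}

The right-hand side does not change when $(V,W)$ is replaced by $(LV,W/L)$. This is why the estimates below do not depend on the length $L$ of the trajectories. Writing $\nabla_Lf=(LVf,\,Wf/L)$, we get
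\begin{equation}\label{equ:energy}
\|\nabla f_0\|^2\le2\,\|\nabla_Lf\|^2\qquad\text{for every }L\ge1 .
\end{equation}

\subsection{Locally isometric immersions of ellipses}

Fix $L\ge1$. For $q=(x,v)\in M$ and $w=(a,b)\in\R^2$, follow the geodesic from $x$ with initial vector $La\,v+(b/L)\,v^\perp$ for unit time, and transport $v$ along it. If this geodesic avoids $\Sigma$, denote the resulting vector by $q+w$. The map $q\mapsto q+w$ preserves $m$ on its domain, and its inverse is $q\mapsto q-w$.

Let $d_L(q)$ be the supremum of the radii $r$ such that $q+w$ is defined for all $|w|<r$. For $r\le d_L(q)$, the map $w\mapsto\mathrm{pr}(q+w)$ on $\{|w|<r\}$ has Jacobian one. It parametrizes a locally isometric immersion into $X\setminus\Sigma$ of an ellipse with semi-axes $rL$ and $r/L$. \emph{Any two distinct points in the image of this ellipse illuminate each other}, because the ellipse is convex.

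In the coordinate $w$, the operator $\nabla_L$ is the usual gradient and $d_L$ is $1$-Lipschitz. The set $\{d_L\ge r\}$ lies at distance at least $r/L$ from $\Sigma$, so it is relatively compact in $M$.

\begin{lem}\label{lem:volume}
For all $L\ge1$ and $r>0$, we have $m\{d_L\le r\}\le\Theta r^2/2$.
\end{lem}

\begin{proof}
If $d_L(x,v)\le r$, there is a trajectory from a singularity to $x$ whose length $s$ and angle $\psi$ with $v$ satisfy
\[
s^2(L^{-2}\cos^2\psi+L^2\sin^2\psi)\le r^2 .
\]
Let $\varphi$ be its initial direction, which ranges over circles of total length $\Theta$. In the coordinates $(\varphi,s,\psi)$, the measure $m$ is $s\,d\varphi\,ds\,d\psi/2\pi$. The integral of $s\,ds\,d\psi$ over the region above is the area $\pi r^2$ of the ellipse.
\end{proof}

Fix a smooth, even, nonnegative function $\phi$ of integral one, compactly supported in the open unit disc. Put $\phi_r(w)=r^{-2}\phi(w/r)$. On $\{d_L>r\}$ define
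\[
S_rf(q)=\int\phi_r(w)\,f(q+w)\,dw .
\]
This is a convolution in the coordinate $w$, so
\begin{equation}\label{equ:derivative}
\nabla_LS_rf(q)=-\int\nabla\phi_r(w)\,f(q+w)\,dw
=-\int\nabla\phi_r(w)\,\big(f(q+w)-f(q)\big)\,dw .
\end{equation}

\subsection{Invariant functions}

\begin{prop}\label{prop:invariant}
If $f\in L^\infty(M)$ is invariant under the geodesic flow, then $f_0$ is constant.
\end{prop}

\begin{proof}
We may assume that $f$ is real and $|f|\le1$. Fix $0<\epsilon<1/2$ and put $r=\epsilon^2/2$. Let $\psi$ be equal to $0$ where $d_L\le\epsilon^2$, to $1$ where $d_L\ge\epsilon$, and to $\log(d_L/\epsilon^2)/\log(1/\epsilon)$ in between. By Lemma~\ref{lem:volume}, each dyadic range of values of $d_L$ contributes at most $2\Theta$ to $\int d_L^{-2}\,dm$. Therefore
\[
\|\nabla_L\psi\|^2\le\frac{1}{\log^2(1/\epsilon)}\int_{\epsilon^2<d_L<\epsilon}\frac{dm}{d_L^2}\le\frac{C\Theta}{\log(1/\epsilon)},
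\qquad \|1-\psi\|^2\le\Theta\epsilon^2 ,
\]
where $C$ is an absolute constant.

On $\{d_L>r\}$, for $w=(a,b)$ with $|w|\le r$, we have $q+w=V_{La}W_{b/L}\,q$. By invariance, $f(q+w)=f(W_{b/L}\,q)$ almost everywhere. The flow $W_t$ is strongly continuous on $L^2(M)$. By \eqref{equ:derivative}, both $S_rf-f$ and $\nabla_LS_rf$ therefore tend to zero in $L^2(\{d_L>r\})$ as $L\to\infty$.

The function $u=\psi\,S_rf$ has compact support and $|S_rf|\le1$. Using \eqref{equ:energy}, we obtain
\[
\limsup_{L\to\infty}\|u_0-f_0\|^2\le\Theta\epsilon^2,\qquad
\limsup_{L\to\infty}\|\nabla u_0\|^2\le\frac{2C\Theta}{\log(1/\epsilon)} .
\]
Letting $\epsilon\to0$ shows that the distributional gradient of $f_0$ vanishes on the connected surface $X\setminus\Sigma$.
\end{proof}

\section{Upper bounds on dark pairs}\label{sec:bounds}

\subsection{A kernel that vanishes on dark pairs}

Fix $r=\frac14\Theta^{-1/2}$, and let $\chi_L$ be the indicator function of $\{d_L>3r\}$. By Lemma~\ref{lem:volume},
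\[
c_L:=\int_M\chi_L\,dm\ge\tfrac12\qquad\text{for all }L\ge1 .
\]
Define an operator $A_L\colon L^2(X)\to L^2(M)$ of norm at most one by
\[
A_Lh=\chi_L\,S_r(h\circ\mathrm{pr}).
\]
Below, the constants $C$ do not depend on $L$.

\begin{prop}\label{prop:operator}
\leavevmode
\begin{enumerate}
\item For every $g\in L^2(M)$, we have $\|A_L^*g\|+\|\nabla A_L^*g\|\le C\|g\|$.
\item For every continuous $h$, we have $\big\|A_Lh-\chi_L\int_Xh\big\|\to0$ as $L\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We may assume that $g$ is real. The maps $q\mapsto q+w$ preserve $m$ and $\phi$ is even, so $A_L^*g=f_0$, where $f=S_r(\chi_Lg)$ is extended by zero outside $\{d_L>r\}$. Since $d_L$ is $1$-Lipschitz, $f$ vanishes on $\{d_L\le2r\}$. Thus $f$ has compact support, and \eqref{equ:derivative} gives $\|\nabla_Lf\|\le\|\nabla\phi_r\|_{L^1}\|g\|$. Now apply \eqref{equ:energy}.

(2) For $w=(a,b)$ with $|w|\le r<d_L(q)$, the points $\mathrm{pr}(q+w)$ and $\mathrm{pr}(V_{La}q)$ are at distance at most $r/L$. Up to an error that tends to zero uniformly, $A_Lh(q)$ is therefore
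\[
\chi_L(q)\iint\phi_r(a,b)\,h(\mathrm{pr}(V_{La}q))\,da\,db .
\]
By the mean ergodic theorem, the integral converges in $L^2(M)$ to the orthogonal projection of $h\circ\mathrm{pr}$ on the invariant functions. For bounded invariant $f$, Proposition~\ref{prop:invariant} gives
\[
\int_M(h\circ\mathrm{pr})\,f=\int_Xhf_0=\int_Xh\cdot\int_Mf .
\]
So this projection is the constant $\int_Xh$.
\end{proof}

The operator $A_L$ has the kernel
\[
U_L(q,x)=\chi_L(q)\sum_{w\,:\,\mathrm{pr}(q+w)=x}\phi_r(w).
\]
For fixed $L$, it vanishes for $x$ near $\Sigma$. It is smooth in $x$, with bounds uniform in $q$, because the number of nonzero terms is bounded. Hence $A_L^*A_L$ has the smooth, symmetric, nonnegative kernel
\[
K_L(x,y)=\int_MU_L(q,x)\,U_L(q,y)\,dm(q).
\]
If $K_L(x,y)>0$, then $x$ and $y$ lie in the image of one immersed ellipse. Consequently,
\begin{equation}\label{equ:vanish}
K_L(x,y)=0\quad\text{for every $L$ and every dark pair with }x\ne y .
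\end{equation}

\subsection{Regularity of the kernel}

Take two embedded open squares in $X\setminus\Sigma$, and regard each as a fundamental domain of a torus $\mathbb T^2$. Let $\rho$ and $\rho'$ be smooth real functions with compact support in the first and in the second square. Consider the function
\[
k_L(x,y)=\rho(x)\,K_L(x,y)\,\rho'(y)
\]
on $\mathbb T^4$. Proposition~\ref{prop:operator}(1) and its dual give
\begin{equation}\label{equ:dual}
\|\rho A_L^*g\|_{H^1(\mathbb T^2)}\le C\|g\|,\qquad
\|A_L(\rho h)\|\le C\|h\|_{H^{-1}(\mathbb T^2)},
\end{equation}
and likewise for $\rho'$.

\begin{prop}\label{prop:sobolev}
For every $0<s<1$, the function $k_L-c_L\,\rho\otimes\rho'$ tends weakly to zero in $H^s(\mathbb T^4)$ as $L\to\infty$.
\end{prop}

\begin{proof}
For $j\in\Z^2$, let $\mathbf e_j$ be the corresponding character of $\mathbb T^2$, and put $\langle j\rangle=1+|j|$. Integrating $k_L(x,y)$ against $\mathbf e_{-j}(x)$ gives the function $\rho'A_L^*A_L(\rho\,\mathbf e_{-j})$ of $y$. By \eqref{equ:dual}, its $H^1$ norm is at most $C\langle j\rangle^{-1}$. In terms of Fourier coefficients,
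\[
\sum_{j'\in\Z^2}\langle j'\rangle^2\,|\hat k_L(j,j')|^2\le C\langle j\rangle^{-2}.
\]
If $|j|\le|j'|$, then $\langle j'\rangle^{2s}\le\langle j\rangle^{2s-2}\langle j'\rangle^2$. Hence
\[
\sum_{|j|\le|j'|}\langle j'\rangle^{2s}\,|\hat k_L(j,j')|^2\le C\sum_{j\in\Z^2}\langle j\rangle^{2s-4}<\infty .
\]
The terms with $|j'|\le|j|$ are symmetric. So $k_L$ is bounded in $H^s(\mathbb T^4)$.

By Proposition~\ref{prop:operator}(2), for continuous real $h$ and $h'$,
\[
\langle A_Lh,A_Lh'\rangle-c_L\int_Xh\int_Xh'\longrightarrow0 .
\]
So each Fourier coefficient of $k_L-c_L\,\rho\otimes\rho'$ tends to zero. Together with boundedness, this gives weak convergence.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:all} and Corollary~\ref{cor:slices}}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
(1) The diagonal and the pairs with a singular coordinate form a set of dimension two. Outside this set, $Z(X)$ is relatively closed by Lemma~\ref{lem:open}.

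Suppose that $\dim Z(X)>2$. Then there is a compact set $Z'\subset Z(X)$ of dimension greater than two that avoids the diagonal and lies in a product of two squares. Choose $\rho,\rho'$ with $\rho\otimes\rho'=1$ on $Z'$, and $0<s<1$ with $4-2s<\dim Z'$.

By Frostman's lemma, $Z'$ carries a probability measure $\mu$ of finite $(4-2s)$-energy. By the Fourier formula for the energy, $\mu\in H^{-s}(\mathbb T^4)$; see \cite[Chapters~8 and~12]{Mat}. Proposition~\ref{prop:sobolev} gives
\[
\int k_L\,d\mu-c_L\longrightarrow0 .
\]
But the integral is zero by \eqref{equ:vanish}, while $c_L\ge\frac12$. This is a contradiction.

(2) After passing to subsets of positive capacity, we may assume that $B$ and $B'$ lie in squares of $X\setminus\Sigma$. They carry probability measures $\nu$ and $\nu'$ of finite logarithmic energy. These measures have no atoms and belong to $H^{-1}$.

Put $A_L\nu=\int U_L(\cdot,x)\,d\nu(x)$. Mollifying $\nu$ gives smooth probability densities that converge to $\nu$ in $H^{-1}$. Since \eqref{equ:dual} is uniform in $L$, Proposition~\ref{prop:operator}(2) extends to $\|A_L\nu-\chi_L\|\to0$. The same holds for $\nu'$. Hence
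\[
\iint K_L\,d\nu\,d\nu'=\langle A_L\nu,A_L\nu'\rangle=c_L+o(1),
\]
which is positive for large $L$. The diagonal is $\nu\otimes\nu'$-null, so by \eqref{equ:vanish} some pair in $B\times B'$ is not dark.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slices}]
Write $\mathcal H^a$ for Hausdorff measure. Eilenberg's inequality \cite[2.10.25]{Fed}, applied to the projection of $Z(X)$ on the first factor, gives
\[
\int^*\mathcal H^a(D_x)\,d\mathcal H^b(x)\le C\,\mathcal H^{a+b}(Z(X)).
\]
The right-hand side vanishes when $a+b>2$. Taking $b=2$ and $a\to0$ proves the first assertion. Taking $a=2$ and $b\to0$ proves the second.
\end{proof}

\section{Application to irrational billiards}\label{sec:billiard}

Let $P$ be a polygon. Gluing $P$ to its mirror image along the boundary gives a flat surface $X_P$, the \textit{pillowcase} of $P$, whose singularities are the vertices. It is a flat sphere when $P$ is simple. The billiard paths of $P$ are the images of the trajectories of $X_P$ under the folding map $X_P\to P$. So every lift of a dark pair of $P$ is a dark pair of $X_P$.

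\begin{proof}[Proof of Theorem~\ref{thm:billiard}]
(1) For $n\ge4$, pillowcases are nowhere dense in $\mathcal F_n$, so we repeat the proof of Theorem~\ref{thm:generic} within the space of polygons. The surface $X_P$ depends continuously on the vertices of $P$. By Lemma~\ref{lem:open}, the simple $n$-gons with a fully lit pillowcase form an open set, and these polygons have no dark pair.

For density, let $P_0$ be a simple $n$-gon with angles $\pi\alpha_i^0$. By the Schwarz--Christoffel formula, it is similar to the image of the upper half-plane under a primitive of $\omega_{z^0}$, for the exponents $\alpha^0$ and some real configuration $z^0$. If $z$ is real and $(z,\alpha)$ is close to $(z^0,\alpha^0)$, the same formula gives a simple $n$-gon close to $P_0$. Its pillowcase is $X(z,\alpha)$, up to scale.

Choose $\alpha$ as in Proposition~\ref{prop:dense}. By Lemma~\ref{lem:general}, we can then choose $z$ real and general. As in Section~\ref{sub:generic}, the sphere $X(z,\alpha)$ is fully lit.

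(2) Identify $P$ with one of the two halves of $X_P$. For $x\in P$, the points of $P$ that no billiard path from $x$ reaches are contained in $D_x$. Corollary~\ref{cor:slices} gives both assertions. Since that corollary holds in every genus, they also hold for polygons with holes.
\end{proof}

\end{document}
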